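\documentclass[11pt,oneside,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs,geometry,titlesec}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\titleformat{\paragraph}[runin]{\normalsize}{\theparagraph}{3pt}{}
\titlespacing{\paragraph}{0pt}{12pt}{10pt}
\renewcommand{\theparagraph}{(\arabic{section}.\arabic{subsection}.\arabic{paragraph})}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\AH}{\mathscr H}
\newcommand{\mO}{\mathscr O}
\newcommand{\mV}{\mathscr V}
\newcommand{\Lie}{\mathcal L}
\newcommand{\qi}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
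\DeclareMathOperator{\im}{Im}

\title{Compact $G_2$-manifolds with isolated conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct compact spaces with holonomy $G_2$ whose singularities are isolated and modelled on the Bryant--Salamon cone over $S^3\times S^3$ and on its free quotients. They are close to circle bundles with short fibres over the quotient of a nodal Calabi--Yau threefold by an antiholomorphic involution. Most of the nodes give rise to conical singularities. The others are replaced by families of Atiyah--Hitchin manifolds over small $3$-spheres, whose volumes balance the curvature of the circle bundle. The main analytical ingredient is a uniform weighted estimate for the projection onto exact $3$-forms. An explicit double octic yields an example with $47$ singular points, $40$ of which have link $S^3\times S^3$.
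\end{abstract}

{\small\tableofcontents}

\section{Introduction and motivation}

This paper deals with the singularities that a compact space with holonomy $G_2$ can have. The classical examples of compact $G_2$-manifolds are obtained by gluing \cite{Joyce,Kovalev,CHNP,JK}, so each of them lies near a degenerate limit. For twisted connected sums the limit is an infinitely long neck. Langlais \cite{Langlais} developed the linear analysis of this limit and used it to describe the light states of the corresponding compactifications of M-theory. He later showed that the orbifold limits of Joyce's examples lie at finite distance in the moduli space \cite{Langlais2}.

Another kind of degenerate geometry has been expected since the work of Bryant and Salamon \cite{BS}: an isolated point near which the metric is asymptotic to a cone with holonomy $G_2$. Such points are central to the physics of M-theory \cite{Acharya,AMV,AW,AcW}. There is also a well-developed mathematical theory of compact $G_2$-manifolds with isolated conical singularities. Karigiannis \cite{Karigiannis} studied their desingularisations and Karigiannis--Lotay \cite{KL} their deformations. To our knowledge, however, no example has been constructed. Joyce--Karigiannis \cite{JK} proposed a conjectural approach, and Chen \cite{Chen} studied twisted connected sums with nodal singularities along circles. Our purpose is to prove that compact examples with isolated conical singularities exist.

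The closest earlier work is that of Foscolo, Haskins and Nordstr\"om. They constructed complete $G_2$-metrics on circle bundles over asymptotically conical Calabi--Yau threefolds \cite{FHN1}. They also found a non-compact $G_2$-space with one conical singularity, whose end is a circle bundle over the conifold \cite{FHN2}. This space is one of our building blocks, and the idea of reaching compact examples through a collapsing circle is theirs. The obstacle is that a circle bundle over a compact Calabi--Yau manifold cannot carry an invariant Ricci-flat metric unless it is flat. One expects to get around this by dividing by an involution and inserting Atiyah--Hitchin manifolds, which have negative mass. This was done by Foscolo for K3 surfaces \cite{Foscolo} and is suggested by the physics of orientifolds \cite{KM}.

Our observation is that the Atiyah--Hitchin manifolds can themselves be placed at nodes. If the circle has length of order $\eps$, we fibre them over vanishing spheres of radius of order $\eps^{1/3}$. No special Lagrangian submanifold has to be found in the compact threefold, and the only global constraint is a linear relation in cohomology which is easy to check. The local geometry of an orientifold on the vanishing sphere was discussed in \cite{HHPRW}, and complete $G_2$-metrics with the corresponding dihedral type of end are constructed in \cite{FHN3}. We shall only need an approximate model, which we write down explicitly.

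\paragraph*{\textbf{Organisation of the paper.}} Section \ref{s:setup} introduces the gluing data and states the results. The local models are described in Section \ref{s:models} and assembled into an approximate solution in Section \ref{s:approx}. Section \ref{s:linear} contains the linear analysis, and in Section \ref{s:nonlinear} we remove the torsion. An example satisfying our hypotheses is given in Section \ref{s:example}.

\section{Setup and discussion of results}\label{s:setup}

\subsection{Two cones}

\paragraph{} We write $\Theta(\varphi)=*_\varphi\varphi$ for the dual $4$-form of a $G_2$-structure $\varphi$. The structure is torsion-free when $d\varphi=0=d\Theta(\varphi)$. Let $G=SU(2)\times SU(2)$ and let $\qi_1,\qi_2,\qi_3$ be the standard unit quaternions. Denote by $e_i,e_i'$ the left-invariant $1$-forms on the two factors dual to $\qi_i/2$, and put $u_i=e_i-e_i'$ and $v_i=\frac12(e_i+e_i')$. We often omit wedge signs, and $(i,j,k)$ always denotes a cyclic permutation of $(1,2,3)$. Then
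\begin{equation}\label{eq:MC}
du_i=-u_jv_k-v_ju_k,\qquad dv_i=-v_jv_k-\tfrac14u_ju_k .
\end{equation}
Subgroups of $SU(2)$ act freely on $G$ by diagonal right multiplication. We shall use $U(1)=\exp(\R\qi_3)$, its cyclic subgroups $\Z_n$, and the quaternion group $Q_8$.

The \emph{Bryant--Salamon cone} is $C=(0,\infty)\times G$ with the torsion-free structure
\[
\varphi_C=\tfrac{\sqrt3}{54}\,d\big(r^3(u_1v_1+u_2v_2+u_3v_3)\big).
\]
It has holonomy $G_2$, and its link is the homogeneous nearly K\"ahler $S^3\times S^3$.

Let $M$ be a compact connected space which is a smooth $7$-manifold $M^\circ$ away from finitely many points, and let $\varphi$ be a torsion-free $G_2$-structure on $M^\circ$. Let $\Gamma$ be a finite group of automorphisms of $C$ acting freely. A point of $M\setminus M^\circ$ is a \emph{conical singularity modelled on $C/\Gamma$} if it has a punctured neighbourhood identified with $\{r<r_*\}\subset C/\Gamma$ in such a way that
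\[
|\nabla^l(\varphi-\varphi_C)|=O(r^{\nu-l})\qquad\text{for some }\nu>0\text{ and all }l\ge0 .
\]
This is the notion used in \cite{Karigiannis,KL}.

\paragraph{} Let $\Sigma=G/U(1)\simeq S^2\times S^3$. The \emph{conifold} is the Calabi--Yau cone $N=(0,\infty)\times\Sigma$ with
\[
\omega_0=\tfrac16d(r^2u_3),\qquad \re\Omega_0=\tfrac1{18}d\big(r^3(u_1v_1+u_2v_2)\big).
\]
It is the smooth part of $\{z_1^2+\dots+z_4^2=0\}\subset\C^4$, with $r^3$ proportional to $|z|^2$ \cite{CdlO}. The action of $\qi_1$ is complex conjugation. The form $v_3$ has period $4\pi$ on the fibres of $G\to\Sigma$. Its differential has type $(1,1)$ on $N$, and $[dv_3/4\pi]$ generates $H^2(\Sigma;\Z)$. The closed form $u_{123}=u_1u_2u_3$ spans $H^3(\Sigma;\R)$. By \eqref{eq:MC} we have $u_3\wedge(du_3)^2=2u_{123}\wedge dv_3$. Hence, when $\Sigma$ is oriented as the boundary of $\{r\le1\}$,
\begin{equation}\label{eq:c0}
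c_0=\frac1{4\pi}\int_\Sigma u_{123}\wedge dv_3>0 .
\end{equation}

\subsection{Gluing data}

\paragraph{} Our starting point is a threefold satisfying the following hypothesis.
\begin{itemize}
\item[(H1)] $X$ is a polarised projective threefold with trivial canonical bundle, whose singularities are nodes, and which admits a polarised smoothing. It carries an antiholomorphic involution $\sigma$ which acts by $-1$ on the class of the polarisation and has no fixed point in the smooth locus $X^\circ$.
\end{itemize}
Nodes fixed by $\sigma$ will be called \emph{real}. Let $\omega$ be the Ricci-flat K\"ahler form in the class of the polarisation. By uniqueness $\sigma^*\omega=-\omega$. We choose a holomorphic volume form $\Omega$ such that $(\omega,\Omega)$ is an $SU(3)$-structure and $\sigma^*\Omega=\overline\Omega$.

Hein and Sun \cite{HS} proved that every node has a holomorphic chart onto a neighbourhood of the vertex of $N$ in which $\omega=\omega_0+O(r^\delta)$, for some $\delta>0$. Here and below, such an estimate includes the corresponding scale-invariant estimates for all derivatives. We may assume that $\delta\le1$.

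\begin{lem}\label{lem:charts}
The charts can be chosen so that, in addition, $\Omega=\Omega_0+O(r^\delta)$ and $\sigma$ is complex conjugation from the chart at $p$ to the chart at $\sigma(p)$.
\end{lem}

\begin{proof}
In any chart as above $\Omega=f\Omega_0$, where $f$ is holomorphic and $|f(0)|=1$. If $p$ is not real, we multiply $z$ by a phase to obtain $f(0)=1$, and use $\sigma$ to define the chart at $\sigma(p)$.

If $p$ is real, it is an isolated real point, so the real Morse lemma gives a chart in which $\sigma$ is conjugation. The transition to the Hein--Sun chart is $z\mapsto Tz+O(|z|^2)$ with $T\in\C^*\cdot O(4,\C)$, and therefore $\omega=T^*\omega_0+O(r^\delta)$. As $\sigma$ is an isometry, the hermitian matrix $T^\dagger T$ is real. It is a positive multiple of $e^{iS}$ with $S$ real and skew-symmetric, so $S=0$. After a real dilation we have $T^*\omega_0=\omega_0$ and $f(0)=\pm1$. A reflection in $O(4)$ corrects the sign.
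\end{proof}

\paragraph{} Fix such charts. The \emph{charge} $k_p(D)$ of a class $D\in H^2(X^\circ;\R)$ at a node $p$ is defined by requiring that $D$ restrict to $k_p(D)[dv_3/4\pi]$ on the link. We regard $[\omega]$ as an element of $H^2(X)=H^2_c(X^\circ)$, so that the triple products $D\cdot D'\cdot[\omega]$ are defined. The remaining hypotheses are as follows.
\begin{itemize}
\item[(H2)] $L$ is a holomorphic line bundle on $X^\circ$ with an antiholomorphic, fibrewise antilinear involution covering $\sigma$. All the integers $k_p=k_p(c_1(L))$ are non-zero.
\item[(H3)] $\mO$ is a non-empty set of real nodes, not containing every node, with $k_p=-4$ for $p\in\mO$. There are numbers $\tau_p>0$ such that
\begin{equation}\label{eq:balance}
D\cdot c_1(L)\cdot[\omega]=\sum_{p\in\mO}\tau_p\,k_p(D)\qquad\text{for all }D\in H^2(X^\circ;\R).
\end{equation}
\end{itemize}
We call \eqref{eq:balance} the \emph{balancing condition}. It implies that $c_1(L)\cdot[\omega]^2=0$ and $c_1(L)^2\cdot[\omega]=-4\sum\tau_p$. Thus the negative charge of the Atiyah--Hitchin manifold has the sign required by the Hodge index theorem.

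\subsection{Results and strategy}

\paragraph{} We can now state the gluing theorem and its main application.

\begin{thm}\label{thm:main}
Assume (H1)--(H3). For every sufficiently small $\eps>0$ there is a compact space $M_\eps$ with a torsion-free $G_2$-structure of holonomy $G_2$, all of whose singularities are isolated and conical. The singular points correspond to the $\sigma$-orbits of nodes $p\notin\mO$, and are modelled on cones $C/\Gamma_p$. The group $\Gamma_p$ is cyclic of order $|k_p|$ if $p$ is not real, and has order $2|k_p|$ if $p$ is real. As $\eps\to0$, the spaces $M_\eps$ converge to $X/\sigma$ in the Gromov--Hausdorff sense.
\end{thm}

\begin{thm}\label{thm:example}
There exists a compact space with holonomy $G_2$ which has exactly $47$ singular points, all of them conical. Forty are modelled on the Bryant--Salamon cone over $S^3\times S^3$, and seven on free quotients of this cone by $\Z_4$.
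\end{thm}

\begin{rem}
Our construction does not produce the cones over $\C\PP^3$ and $SU(3)/T^2$, which are among those associated with chiral fermions in \cite{AW,AcW}. Nor do we claim that the examples are limits of smooth compact $G_2$-manifolds.
\end{rem}

\paragraph{} The proof runs as follows. We construct a closed $G_2$-structure $\varphi$ and a closed $4$-form $\Psi$ such that $\Psi-\Theta(\varphi)$ is bounded by a small positive power of $\eps$. The balancing condition is what allows $\varphi$ to be closed. This error is far too large for Joyce's existence theorem, which in any case requires a smooth manifold. We keep his formulation of the equation, and regard it as a fixed-point problem involving the $L^2$-projection $\Pi$ onto exact $3$-forms.

The advantage of $\Pi$ over the inverse of the Laplacian is that its $L^2$-norm is at most $1$, whatever the low eigenvalues may be. In contrast with \cite{Langlais}, we therefore need no substitute kernel. A blow-up argument turns the $L^2$-bound into a uniform bound in weighted H\"older spaces. At a singular point $\Pi$ may produce terms which do not decay. We show that they are Lie derivatives of $\varphi$, and subtract them at each step of the iteration.

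\section{Invariant models}\label{s:models}

\subsection{Closed pairs}

A \emph{closed pair} $(\varphi,\Psi)$ consists of a closed $3$-form and a closed $4$-form. We say that it is \emph{$E$-close} to a $G_2$-structure $\varphi'$ if $\varphi-\varphi'$ and $\Psi-\Theta(\varphi')$ are $O(E)$ for the metric of $\varphi'$. If $E$ is small, then $\varphi$ is a $G_2$-structure and $\Psi-\Theta(\varphi)=O(E)$.

Given nowhere vanishing functions $a_i,b_i$ of a variable $t$, the coframe $(dt,a_iu_i,b_iv_i)$ is orthonormal for the $G_2$-structure
\begin{equation}\label{eq:diag}
\begin{aligned}
\varphi[a,b]&=a_1a_2a_3\,u_{123}-\sum a_ib_jb_k\,u_iv_jv_k+\sum a_ib_i\,dt\,u_iv_i,\\
\Theta(\varphi[a,b])&=b_1b_2b_3\,dt\,v_{123}-\sum a_ja_kb_i\,dt\,u_ju_kv_i-\sum a_ja_kb_jb_k\,u_ju_kv_jv_k .
\end{aligned}
\end{equation}
On the other hand, a constant $P$ and functions $A_i,U_i,W$ of $t$ define a closed pair
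\[
\varphi=Pu_{123}+d\Big(\sum A_iu_iv_i\Big),\qquad \Psi=d\Big(Wv_{123}-\sum U_iu_ju_kv_i\Big).
\]
Expanding with \eqref{eq:MC}, we find
\begin{equation}\label{eq:pair}
\begin{aligned}
\varphi&=\Big(P+\tfrac14\sum A_i\Big)u_{123}-\sum(A_j+A_k-A_i)\,u_iv_jv_k+\sum A_i'\,dt\,u_iv_i,\\
\Psi&=W'dt\,v_{123}-\sum U_i'\,dt\,u_ju_kv_i-\sum\big(\tfrac14W+U_j+U_k-U_i\big)u_ju_kv_jv_k .
\end{aligned}
\end{equation}
All these forms are $Q_8$-invariant. They are $U(1)$-invariant when the functions with indices $1$ and $2$ agree.

\subsection{The building blocks}

\paragraph{} For $\ell\ne0$, the model for a circle bundle over the conifold is
\[
\varphi_{0,\ell}=\re\Omega_0+\ell\,\omega_0\wedge v_3\qquad\text{on }(0,\infty)\times G .
\]
It is not torsion-free, but it describes the end of a torsion-free structure.

\begin{thm}[Foscolo--Haskins--Nordstr\"om \cite{FHN2}]\label{thm:FHN}
There is a torsion-free $G_2$-structure on $Z=(0,\infty)\times G$ of the form $\varphi_Z=d\big(A_1(r)(u_1v_1+u_2v_2)+A_3(r)u_3v_3\big)$ such that
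\[
\varphi_Z=\varphi_C+O(r^{\nu_0})\ \text{ as }r\to0,\qquad \varphi_Z=\varphi_{0,1}+O(r^{-1})\ \text{ as }r\to\infty,
\]
where $\nu_0=\frac12(\sqrt{145}-7)>2$.
\end{thm}

The map $(g,g')\mapsto(g',g\qi_3)$ preserves $u_1v_1$, $u_2v_2$ and $v_3$, and changes the sign of $u_3$. Using this map and rescaling, we obtain for every $\ell\neq0$ a torsion-free structure $\varphi_{Z,\ell}$ with a conical singularity, equal to $\varphi_{0,\ell}+O(|\ell|/r)$ for $r\ge|\ell|$. It is exact, and it is invariant under $U(1)$ and $\qi_1$.

\paragraph{} Let $P=s^3>0$. Stenzel's Calabi--Yau structure on $T^*S^3$ \cite{CdlO,Stenzel} is
\[
\omega_P=d(mu_3),\qquad\re\Omega_P=Pu_{123}+d\big(A(u_1v_1+u_2v_2)\big).
\]
Here $t$ is the distance to the zero section, and $m,A$ are the positive solutions of
\[
A'=m,\qquad mm'=\sqrt{A^2+2PA},\qquad m(0)=A(0)=0 .
\]
For $t\le s$ we have $m=st(1+O(t^2/s^2))$, and $m$ is comparable to $t(s+t)$ everywhere. If we define $r$ by $m=r^2/6$, then $(\omega_P,\Omega_P)=(\omega_0,\Omega_0)+O(s^3/r^3)$ for $r\ge s$. The element $\qi_1$ acts by $-1$ on the fibres of $T^*S^3$.

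The $G_2$-structure $\varphi_{P,\ell}=\re\Omega_P+\ell\,\omega_P\wedge v_3$ is of the form \eqref{eq:diag}, with
\[
a_1^2=a_2^2=\frac{P+A/2}{m'},\qquad a_3=m',\qquad b_1^2=b_2^2=\frac{2A}{m'},\qquad b_3=\ell .
\]
Consider the closed pair defined by $P$ and
\begin{equation}\label{eq:stenzelpair}
A_1=A_2=A,\quad A_3=\ell m,\quad U_1=U_2=\tfrac12m^2,\quad U_3=\ell\int_0^ta_1^2,\quad W=\ell\int_0^tb_1^2 .
\end{equation}
We have $a_1b_1=m$, $a_1^2+\frac14b_1^2=(mm')'$ and $a_1^2-\frac14b_1^2=P/m'$. Comparing \eqref{eq:diag} with \eqref{eq:pair} therefore gives
\[
\varphi-\varphi_{P,\ell}=-\ell m\,u_3\wedge dv_3,\qquad\Psi-\Theta(\varphi_{P,\ell})=\ell\Big(\int_0^t\frac P{m'}\Big)u_1u_2v_1v_2 .
\]
The norms of these forms are $O(|\ell|m/A)$ and $O(|\ell|s^2t/m^2)$. Hence the pair is $(|\ell|/t)$-close to $\varphi_{P,\ell}$ for $t\ge|\ell|$.

\paragraph{} When $\ell<0$, the region $t\lesssim|\ell|$ can be filled in with the Atiyah--Hitchin manifold $\AH$. We recall its properties from \cite{AH,GM}. It is a complete hyperk\"ahler $4$-manifold with an isometric action of $SU(2)$ rotating the hyperk\"ahler triple. The principal orbits are $SU(2)/Q_8$, and $\AH$ retracts onto the singular orbit $\R\PP^2$. In terms of the Maurer--Cartan forms, the metric is $dt^2+\sum b_i^2e_i^2$, where $b_1(0)=0$ and
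\begin{equation}\label{eq:AH}
(b_jb_k)'=b_j+b_k-b_i .
\end{equation}
We fix the scale so that at infinity, up to terms decaying exponentially in $x/|\ell|$,
\begin{equation}\label{eq:AHasymp}
b_1=b_2=xV^{1/2},\qquad b_3=\ell V^{-1/2},\qquad dt=V^{1/2}dx,\qquad V=1+\ell/x .
\end{equation}
The curvature decays cubically. There is a smooth double cover $\widetilde\AH$ with principal orbits $SU(2)/\langle\qi_1\rangle$.

Let $B=G\times_{SU(2)}\AH$. This is a bundle over $S^3=G/SU(2)$, with the connection given by $(v_1,v_2,v_3)$, and $\{t>0\}\subset B$ is $(0,\infty)\times G/Q_8$. Let $\varphi_B=\varphi[a,b]$, with $a_i=s$ and with the Atiyah--Hitchin functions $b_i$. It is built from the volume form of the base and the hyperk\"ahler triple, so it is smooth on $B$. Consider the closed pair defined by $P=s^3$ and
\begin{equation}\label{eq:AHpair}
A_i=\tfrac12sb_i(b_j+b_k),\qquad U_i=sA_i,\qquad W=\int_0^tb_1b_2b_3 .
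\end{equation}
This pair is also smooth on $B$. Indeed $H^2(\AH;\R)=H^4(\AH;\R)=0$, so by averaging the triple and the volume form of $\AH$ have smooth equivariant primitives. By $Q_8$-invariance and \eqref{eq:AH} these are, up to constant factors, $(A_ie_i)_i$ and $We_{123}$. From \eqref{eq:pair} and \eqref{eq:AH} we obtain
\[
\varphi-\varphi_B=\tfrac14\Big(\sum A_i\Big)u_{123},\qquad\Psi-\Theta(\varphi_B)=-\tfrac14W\sum u_ju_kv_jv_k .
\]
Thus the pair is $\big((t+|\ell|)^2/s^2\big)$-close to $\varphi_B$ for $t\le s$.

\begin{lem}\label{lem:B}
Let $\ell=-2\eps$ and let $P=s^3$ be a fixed positive multiple of $\eps$. For small $\eps$ there is a closed pair on $B$ which is given by \eqref{eq:AHpair} for $t\le\eps^{2/3}$ and by \eqref{eq:stenzelpair} for $t\ge2\eps^{2/3}$. It is $\eps^{1/4}$-close to $\varphi_B$ for $t\le2\eps^{2/3}$.
\end{lem}

\begin{proof}
For $t\in[\eps^{2/3},2\eps^{2/3}]$, both $t^2/s^2$ and $(\eps/t)\log(t/\eps)$ are $O(\eps^{1/4})$. By \eqref{eq:AHasymp}, each of the two sets of functions then satisfies
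\[
A_1,A_2\approx\tfrac12st^2,\qquad A_3\approx\ell st,\qquad U_1,U_2\approx\tfrac12s^2t^2,\qquad U_3\approx\ell s^2t,\qquad W\approx\tfrac13\ell t^3
\]
with relative error $O(\eps^{1/4})$. Moreover $A_1-A_2$ and $U_1-U_2$ are smaller than any power of $\eps$. Interpolating with a cutoff function of $t/\eps^{2/3}$ preserves these properties. By \eqref{eq:pair}, the resulting pair is $\eps^{1/4}$-close to $\varphi[a,b]$ with $a=(s,s,s)$ and $b=(t,t,\ell)$. In this region the latter equals $\varphi_B+O(\eps^{1/4})$.
\end{proof}

\section{Construction of approximate solutions}\label{s:approx}

\subsection{The circle bundle}

\paragraph{} Assume (H1)--(H3). A holomorphic line bundle on a punctured Stein neighbourhood of a threefold node is determined by its Chern class. Hence $L$ has a $\sigma$-invariant hermitian metric whose curvature form $F\in2\pi c_1(L)$ equals $\frac12k_p\,dv_3$ near each node $p$. Let $Y\to X^\circ$ be the unit circle bundle and $\theta$ the real connection form with period $2\pi$ and $d\theta=F$. The involution $\sigma$ acts freely on $Y$, and $\sigma^*\theta=-\theta$.

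Since $\Sigma$ is simply connected, near $p$ we may identify $Y$ with $\{r<r_*\}\times G/\Z_{|k_p|}$ so that
\[
\eps\theta=\ell_pv_3,\qquad\ell_p=\tfrac12k_p\eps .
\]
If $p$ is real, $\sigma$ differs from the action of $\qi_1$ by a constant rotation of the fibres. After changing the identification by half of this rotation, $\sigma$ acts as $\qi_1$. Thus the end of $Y/\sigma$ corresponding to $p$ has cross-section $G/\Gamma_p$, where $\Gamma_p=\Z_{|k_p|}$ if $p$ is not real and $\Gamma_p=\langle\Z_{|k_p|},\qi_1\rangle$ if it is. For $p\in\mO$ we have $\Gamma_p=Q_8$ and $\ell_p=-2\eps$.

\paragraph{} Near each node, radial integration gives a primitive $\alpha_p=O(r)$ of $\omega$. Put $t_p=2\pi\tau_p/c_0$ for $p\in\mO$, and $t_p=0$ for the other nodes.

\begin{lem}\label{lem:beta}
There is a $\sigma$-invariant $3$-form $\beta$ on $X^\circ$ such that $d\beta=-F\wedge\omega$ and $\beta=-\alpha_p\wedge F+t_pu_{123}$ near every node $p$.
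\end{lem}

\begin{proof}
Let $\beta_0$ be any $3$-form with the required expression near the nodes. Then $F\wedge\omega+d\beta_0$ is closed and compactly supported. Let $D$ be a closed $2$-form equal to a constant multiple of $dv_3$ near each node; every class has such a representative. By Stokes' theorem and \eqref{eq:c0},
\[
\int_{X^\circ}D\wedge(F\wedge\omega+d\beta_0)=2\pi\,D\cdot c_1(L)\cdot[\omega]-c_0\sum_pt_pk_p(D),
\]
because the boundary terms involving $\alpha_p$ are $O(r^2)$. The right-hand side vanishes by \eqref{eq:balance}. By Poincar\'e duality, $F\wedge\omega+d\beta_0$ has a compactly supported primitive. We subtract it from $\beta_0$ and average over $\sigma$.
\end{proof}

As $F$ has type $(1,1)$, the forms
\begin{equation}\label{eq:bulk}
\varphi_Y=\re\Omega+\eps\,\omega\wedge\theta+\eps\beta,\qquad\Psi_Y=\tfrac12\omega^2+\eps\im\Omega\wedge\theta
\end{equation}
are a closed pair on $Y/\sigma$. Near $p$, the cohomology class of $\varphi_Y$ is $\eps t_p[u_{123}]$. The pair is $E$-close to the $G_2$-structure $\re\Omega+\eps\,\omega\wedge\theta$, where $E=\eps/r$ near $p\notin\mO$, $E=\eps/r^3$ near $p\in\mO$, and $E=\eps$ elsewhere. That structure in turn equals $\varphi_{0,\ell_p}+O(r^\delta)$ near $p$.

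\subsection{Gluing}

\paragraph{} The next lemma allows us to interpolate between closed forms although the circle is short.

\begin{lem}\label{lem:prim}
Let $R\ge|\ell|$, and let $\zeta=O(E)$ be an exact $U(1)$-invariant form of degree $3$ or $4$ on $[R,2R]\times G$, with norms taken for $\varphi_{0,\ell}$. Then $\zeta$ has an invariant primitive which is $O(RE)$, uniformly in $R$ and $\ell$.
\end{lem}

\begin{proof}
Write $\zeta=\zeta'+\zeta''\wedge\ell v_3$ with $\zeta',\zeta''$ basic. The form $\zeta''$ is a multiple of the fibre integral of $\zeta$, so it is exact. By scaling, it has a primitive $\kappa=O(RE)$ on $[R,2R]\times\Sigma$. The form $\zeta-d(\kappa\wedge\ell v_3)=\zeta'\pm\ell\kappa\wedge dv_3$ is basic, closed and $O(E)$. It is exact on the base, because $H^4(\Sigma;\R)=0$ and $H^3(\Sigma;\R)\to H^3(G;\R)$ is injective. It therefore also has a primitive which is $O(RE)$.
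\end{proof}

Define $r_0$ and $r_1$ by $r_0^\delta=\eps/r_0$ and $r_1^\delta=\eps/r_1^3$, so that $\eps\ll r_0\ll1$ and $\eps^{1/3}\ll r_1\ll1$. We modify \eqref{eq:bulk} on each end of $Y/\sigma$.

If $p\notin\mO$, we use the pair $(\varphi_{Z,\ell_p},\Theta(\varphi_{Z,\ell_p}))$ for $r\le r_0$ and add a singular point at $r=0$. On $\{r_0\le r\le2r_0\}$, this pair and \eqref{eq:bulk} are both $(\eps/r_0)$-close to $\varphi_{0,\ell_p}$.

If $p\in\mO$, we replace $\{r\le r_1\}$ by the corresponding compact part of $B$, with the pair of Lemma \ref{lem:B} for $P=\eps t_p$. On $\{r_1\le r\le2r_1\}$, this pair and \eqref{eq:bulk} are both $(\eps/r_1^3)$-close to $\varphi_{0,\ell_p}$.

In each case the two pairs are $U(1)$-invariant on the overlap. The $3$-forms have the same class $\eps t_p[u_{123}]$, and $H^4(G;\R)=0$. We interpolate by cutting off the primitives provided by Lemma \ref{lem:prim}, averaged over $\Gamma_p$. This produces a compact space $M_\eps$ and a closed pair $(\varphi,\Psi)$ on its smooth part $M_\eps^\circ$. For small $\eps$, the form $\varphi$ is a $G_2$-structure. From now on we use its metric and set
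\[
\psi=\varphi-*\Psi .
\]

\paragraph{} Let $\rho$ be equal to $r$ near $p\notin\mO$. Near $p\in\mO$, let it be comparable to $t+\eps$ on $B$ and to $r$ for $r\ge\eps^{1/3}$. Elsewhere let it be comparable to $1$. The models show that $|\nabla^l\mathrm{Rm}|\le C_l\rho^{-2-l}$. After pulling back by the exponential map, the geometry is therefore uniformly bounded on balls of radius $c\rho$. H\"older norms and Schauder estimates will always refer to these local covers, rescaled to unit size.

Given $\mu\in(\frac23,1)$ and $\eta,\nu\in(0,1)$, let $w$ be a weight function comparable to
\[
\begin{cases}(\rho/\eps)^\nu&\rho\le\eps\\(\eps/\rho)^\mu&\rho\ge\eps\end{cases}\quad\text{near }p\notin\mO,\qquad
\begin{cases}(\eps^{1/3}/\rho)^\eta&\rho\le\eps^{1/3}\\(\eps/\rho^3)^\mu&\rho\ge\eps^{1/3}\end{cases}\quad\text{near }p\in\mO,
\]
and to $\eps^\mu$ elsewhere. Let $\|\gamma\|_w$ be the supremum over $x\in M_\eps^\circ$ of $w(x)^{-1}$ times the scale-invariant $C^{1,1/2}$-norm of $\gamma$ near $x$. The fibres of $Y$ have length $2\pi\eps$ and $3\mu<3$, so
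\begin{equation}\label{eq:weight}
\sup w\le C\eps^{-\eta},\qquad\int_{M_\eps^\circ}w^2\le C\eps^{1+2\mu}.
\end{equation}

\begin{prop}\label{prop:error}
The form $\psi$ vanishes on the neighbourhoods $\{r\le r_0\}$ of the singular points. Moreover $\|\psi\|_w\le C\eps^\kappa$, where $\kappa>0$ depends only on $\delta$ and $\mu$.
\end{prop}

\begin{proof}
The first assertion holds by construction. Away from the nodes $\psi=O(\eps)=O(\eps^{1-\mu}w)$. Near $p\notin\mO$ and for $r\ge r_0$, we have $\psi=O(\eps/r)=O(r_0^{\delta(1-\mu)}w)$.

Near $p\in\mO$ there are three regions. For $r\ge r_1$ we have $\psi=O(\eps/r^3)=O(r_1^{\delta(1-\mu)}w)$. For $\eps^{1/3}\le r\le r_1$ we have $\psi=O(\eps/r)=O(r_1^2w)$. On the rest of $B$ we have $\psi=O(\eps^{1/4})$, and $w$ is bounded below.
\end{proof}

\section{Linear analysis}\label{s:linear}

\subsection{Homogeneous forms on cones}

\paragraph{} On a cone of dimension $n$, a homogeneous $q$-form of \emph{rate} $\lambda$ can be written as $r^{\lambda+q}(\frac{dr}r\wedge\alpha+\alpha')$, with $\alpha,\alpha'$ forms on the link. It is closed and co-closed if and only if
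\begin{equation}\label{eq:homog}
d\alpha=(\lambda+q)\alpha',\qquad d^*\alpha'=(\lambda+n-q)\alpha,\qquad d\alpha'=0=d^*\alpha .
\end{equation}
In that case $\Delta\alpha=(\lambda+q)(\lambda+n-q)\alpha$.

In the variable $\log r$, the operator $d+d^*$ is equivalent to the sum of $\partial_{\log r}$ and a self-adjoint elliptic operator on the link. Its critical rates are thus discrete, and no logarithms occur. We use two standard consequences \cite{LM,Langlais}. First, a solution which is $O(r^\lambda)$ on the whole cone is homogeneous of rate $\lambda$. Second, on an asymptotically conical end or near a conical point, the rate of a solution can be improved as far as the right-hand side permits, after subtracting homogeneous solutions at the critical rates which are crossed. The leading term of a $q$-form is again a $q$-form.

\begin{lem}\label{lem:conifold}
Let $\gamma$ be a non-zero closed and co-closed homogeneous form of degree $2$ or $3$ on $N$, with rate $\lambda\in[-3,-1]$. Then either $\lambda=-2$ and $\gamma$ is a harmonic $2$-form on $\Sigma$, or $\lambda=-3$ and $\gamma=\frac{dr}r\wedge\alpha+\alpha'$, where $\alpha$ is a harmonic $2$-form and $\alpha'$ a harmonic $3$-form on $\Sigma$.
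\end{lem}

\begin{proof}
The link is a regular Sasaki--Einstein $5$-manifold. Its eigenvalues on co-closed $1$-forms are at least $8$, and its non-zero eigenvalues on co-closed $2$-forms are strictly greater than $4$ \cite[\S4]{FHN1}. The lemma now follows from \eqref{eq:homog}.
\end{proof}

We fix $\mu\in(\frac23,1)$ so close to $1$ that Lemma \ref{lem:conifold} remains true for $\lambda\in[-3,-\mu]$. Then neither $-\mu$ nor $-3\mu$ is the rate of such a form.

\paragraph{} The cone $C$ does have unwanted solutions, but they are Lie derivatives. This rigidity underlies the deformation theory in \cite{KL}. We prove the form of it that we need.

\begin{lem}\label{lem:cone}
Let $\gamma$ be a closed and co-closed homogeneous $3$-form on $C$ of rate $\lambda\in(-3,0]$. If $\lambda\le-1$, then $\gamma=0$. If $\lambda>-1$, then $\gamma=\Lie_\xi\varphi_C$ for a homogeneous vector field $\xi$ of rate $\lambda+1$.
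\end{lem}

\begin{proof}
Integrating over the link shows that a homogeneous tensor in the kernel of $\nabla^*\nabla$ vanishes if its rate lies in $(-5,0)$, and is parallel if its rate is $0$. There are no non-zero parallel $1$-forms. Since the Laplacian preserves $G_2$-types, $\pi_7\gamma=0$ and $\pi_1\gamma$ is a constant multiple of $\varphi_C=\frac13\Lie_R\varphi_C$, where $R=r\partial_r$. We subtract this multiple.

Now $\gamma=h\diamond\varphi_C$, where $h$ is a trace-free symmetric tensor and $\diamond$ is the infinitesimal action of endomorphisms on forms. The tensor $h$ is annihilated by the Lichnerowicz Laplacian. It is divergence-free, since $\pi_7d\gamma$ is a non-zero multiple of its divergence \cite{Bryant}. We have $\nabla R=\mathrm{Id}$, and the curvature tensor annihilates $R$. Consequently $y=h(R,\cdot)$ is a harmonic, divergence-free $1$-form of rate $\lambda+1$. It vanishes if $\lambda\le-1$.

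Suppose that $\lambda>-1$. The function $f=y(R)$ is harmonic of degree $\lambda+2$. The form $\nabla^2f\diamond\varphi_C=\Lie_{\nabla f}\varphi_C$ is closed, and it is co-closed because its Hodge dual is $-\Lie_{\nabla f}\Theta(\varphi_C)$. As $\nabla^2f(R,R)=(\lambda+2)(\lambda+1)f$, we can subtract a multiple of this form so as to obtain $y(R)=0$. Then $y$ restricts to a co-closed $1$-form on the link with eigenvalue $(\lambda+2)(\lambda+5)\le10$. The link has Einstein constant $5$, so either $y=0$, or $\lambda=0$ and $y$ is dual to a Killing field of $C$. In the second case $h(y,\cdot)$ is divergence-free. Its flux through $\{r=\mathrm{const}\}$ is independent of $r$ and tends to $0$ with $r$. At $r=1$ this flux is $\int|y|^2$. Hence $y=0$ in all cases.

It follows that $\iota_R\gamma=h\diamond\iota_R\varphi_C$. The form $\alpha$ in \eqref{eq:homog} is thus obtained by acting on the nearly K\"ahler $2$-form with a trace-free symmetric tensor. It is a co-closed primitive $(1,1)$-form with eigenvalue $(\lambda+3)(\lambda+4)\in(0,12]$.

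We conclude with the results of Moroianu and Semmelmann \cite{MS}. On co-closed primitive $(1,1)$-forms on $SU(2)^3/SU(2)$, the Laplacian is the Casimir operator. Its value on the representation with highest weights $(n_1,n_2,n_3)$ is $\frac32\sum n_i(n_i+2)$. As $\sum n_i$ must be even, the only possible values in $(0,12]$ are $9$ and $12$. It is shown in \cite{MS} that $12$ does not occur; this is the infinitesimal rigidity of the nearly K\"ahler structure. The value $9$ belongs to $(1,1,0)$ and its permutations. These representations restrict to $\mathrm{Sym}^0\oplus\mathrm{Sym}^2$ on the isotropy group, while $\Lambda^{1,1}_0=\mathrm{Sym}^2\oplus\mathrm{Sym}^4$. Each of them therefore occurs once in the functions and once in the primitive $(1,1)$-forms. For a function $f$ with eigenvalue $\Lambda$, the codifferential of $(dJdf)^{1,1}_0$ is $\frac23(\Lambda-6)Jdf$ \cite{MS}. So $d^*$ is injective on these components. Hence $\alpha=0$, and $\gamma=0$ by \eqref{eq:homog}.
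\end{proof}

Fix $\nu\in(0,1)$ such that $d+d^*$ has no critical rate in $(0,\nu]$ on $C$. Choose homogeneous vector fields whose Lie derivatives form a basis of the solutions in Lemma \ref{lem:cone}. Multiply them by a radial cutoff function supported in $\{r<\frac12\}$ and equal to $1$ near $r=0$, and let $\mV$ be their span. On a quotient of $C$ we do the same with invariant solutions and invariant vector fields.

\begin{lem}\label{lem:tip}
Let $\gamma$ be an exact $3$-form of class $L^2$ on $\{r<1\}\subset Z$. Suppose that $d^*\gamma=d^*\zeta$, where $\zeta$ has finite $C^{1,1/2}$-norm $\|\zeta\|_\nu$ for the weight $r^\nu$. Then there is a unique $\xi\in\mV$ such that $\gamma_0=\gamma-\Lie_\xi\varphi_Z$ is $O(r^\nu)$, and
\[
\|\gamma_0\|_{\nu,\{r<1/2\}}+|\xi|\le C\big(\|\zeta\|_\nu+\|\gamma\|_{L^2}\big).
\]
\end{lem}

\begin{proof}
We improve the rate from $-\frac72$ to $\nu$. By \eqref{eq:homog} no term of rate in $(-4,-3)$ can appear. A term of rate $-3$ is a harmonic $3$-form on the link with the same periods as $\gamma$, so it vanishes. By Lemma \ref{lem:cone}, each remaining term is some $\Lie_\xi\varphi_C$ of rate $\lambda\in(-1,0]$. We subtract $\Lie_\xi\varphi_Z$, which differs from it by $O(r^{\lambda+\nu_0})$, and $\lambda+\nu_0>1>\nu$. The inequality is the usual estimate accompanying this expansion.
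\end{proof}

\subsection{Vanishing theorems}

We need one vanishing theorem for each building block, considered at unit scale.

\begin{lem}\label{lem:Z}
An exact and co-closed $3$-form $\gamma$ on $Z$ which is $O(r^{-1})$ as $r\to0$ and $O(r^{-\mu})$ as $r\to\infty$ vanishes.
\end{lem}

\begin{proof}
We first show that $\gamma$ decays faster than $r^{-3}$. The $U(1)$-average of $\gamma$ and the remainder $\gamma^\perp$ both satisfy the hypotheses. The circle has bounded length, so $\gamma^\perp$ is bounded on each fibre by a multiple of its Lie derivative along the circle. By elliptic estimates at scale $r$, this derivative is smaller than $\gamma^\perp$ by a factor $r^{-1}$. Iterating, we find that $\gamma^\perp$ decays faster than any power.

Write the average as $\gamma_3+\gamma_2\wedge v_3$, with $\gamma_2,\gamma_3$ forms on $N$. If both are $O(r^\lambda)$, then Theorem \ref{thm:FHN} gives $(d+d^*)\gamma_q=O(r^{\lambda-2})$ on $N$. We can therefore improve the rate step by step. By Lemma \ref{lem:conifold} only three terms could prevent us from passing $-3$.
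\begin{itemize}
\item A harmonic $2$-form of $\Sigma$ in $\gamma_2$. This vanishes because $\gamma_2$, being a fibre integral of $\gamma$, is exact.
\item A harmonic $3$-form of $\Sigma$ in $\gamma_3$. This is detected by the limit of the periods of the average over $\{r\}\times SU(2)\times\{1\}$, which are zero.
\item A term $\frac{dr}r\wedge\alpha$ in $\gamma_3$. This is detected by the class in $H^3(\Sigma)$ of the fibre integral of $*\gamma$. That class is zero because $H^4(G)=0$.
\end{itemize}
Thus $\gamma=O(r^{-3-a})$ for some $a>0$. The form $\kappa=-\int_r^\infty\iota_{\partial_r}\gamma$ is a primitive of $\gamma$. It is $O(r^{-2-a})$ at infinity and $O(r^{-2})$ near the vertex. The level sets of $r$ have volume $O(r^5)$ and $O(r^6)$ at these two ends. Both boundary terms in $\int|\gamma|^2=\int d(\kappa\wedge*\gamma)$ therefore vanish.
\end{proof}

\begin{lem}\label{lem:stenzel}
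Let $\gamma$ be a closed and co-closed form on Stenzel's $T^*S^3$ which is $O(r^{-3\mu})$. Assume either that it has degree $2$, or that it has degree $3$ and both $\gamma$ and $*\gamma$ integrate to zero over the zero section. Then $\gamma=0$.
\end{lem}

\begin{proof}
Since $3\mu>2$, Lemma \ref{lem:conifold} leaves only the terms of rate $-3$, and the two periods exclude them. So $\gamma=O(r^{-3-a})$ for some $a>0$, and $\gamma$ is exact. On the end, a global primitive differs from the radial one by a closed form. This closed form is cohomologous to a multiple of $dv_3$ or to zero. Hence $\gamma$ has a global primitive which is $O(r^{-2})$, and we integrate by parts as before.
\end{proof}

The next proof combines an argument in the spirit of \cite[Appendix A]{Walpuski} with one of Hitchin \cite{Hitchin}.

\begin{lem}\label{lem:AH}
A closed and co-closed $3$-form $\gamma$ on $\R^3\times\AH$ which is $O((1+t)^{-\eta})$ vanishes.
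\end{lem}

\begin{proof}
Let $\partial$ denote differentiation along $\R^3$. The Laplacian of $\AH$ is non-negative, so for any cutoff function $\chi$ we have
\[
\int|\partial(\chi\gamma)|^2\le\int\langle\Delta(\chi\gamma),\chi\gamma\rangle=\int|d\chi|^2|\gamma|^2 .
\]
Applying this also to the derivatives of $\gamma$ gives $\int_{B_R}|\partial^4\gamma|^2=O(R^{6-8})$. Thus $\gamma$ is polynomial along $\R^3$, and being bounded it is constant. Its components are then decaying closed and co-closed forms on $\AH$. We orient $\AH$ so that the triple is self-dual. The Bochner formula and the maximum principle dispose of all the components except the anti-self-dual $2$-forms.

Let $\alpha$ be such a component. The refined Kato inequality $|\nabla\alpha|^2\ge\frac32|d|\alpha||^2$ \cite{Seaman} shows that $f=|\alpha|^{1/2}$ satisfies $d^*df\le Cx^{-3}f$ weakly on the end. For $0<a<1$, the function $x^{-a}$ is a supersolution of this inequality near infinity. We compare $f$ with $C'x^{-7/8}+bx^{-\eta/4}$ and let $b\to0$. This gives $\alpha=O(x^{-7/4})$.

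Let $\xi$ be a Killing field of the $SU(2)$-action, so that $|\xi|=O(x)$ and $|\nabla\xi|=O(1)$. The form $\Lie_\xi\alpha=d\iota_\xi\alpha$ is anti-self-dual and $O(x^{-7/4})$. Hence
\[
\int_{x\le R}|\Lie_\xi\alpha|^2=-\int_{x=R}\iota_\xi\alpha\wedge\Lie_\xi\alpha=O(R^{-1/2}),
\]
and $\alpha$ is invariant. But the principal isotropy group $Q_8$ acts by non-trivial characters on all the forms $dt\wedge e_i$ and $e_j\wedge e_k$. So $\alpha=0$.
\end{proof}

\subsection{The projection onto exact forms}

Let $\Pi$ be the orthogonal projection of $L^2(\Lambda^3T^*M^\circ_\eps)$ onto the closure of $d\Omega^2_c(M^\circ_\eps)$. The form $\Pi\zeta$ is closed and satisfies $d^*\Pi\zeta=d^*\zeta$. It is exact, because it pairs to zero with every compactly supported closed $4$-form.

After rescaling by $\eps^{-1}$, the neighbourhood $\{r<\eps\}$ of each singular point is independent of $\eps$, and Lemma \ref{lem:tip} applies to it. Let $\mV_\eps$ be the direct sum of the corresponding spaces $\mV$, with fixed norms in the rescaled picture.

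\begin{prop}\label{prop:Pi}
There is a constant $C$ such that the following holds for all small $\eps$. If $\|\zeta\|_w<\infty$, there is a unique decomposition $\Pi\zeta=\gamma+\Lie_\xi\varphi$ with $\xi\in\mV_\eps$ and $\|\gamma\|_w<\infty$. It satisfies
\[
\|\gamma\|_w+|\xi|\le C\|\zeta\|_w .
\]
\end{prop}

\begin{proof}
Let $\widetilde w$ be the weight obtained from $w$ by replacing $(r/\eps)^\nu$ with $\eps/r$ near the singular points. By Lemma \ref{lem:tip}, the norm $\|\Pi\zeta\|_{\widetilde w}$ is finite, and it suffices to bound it by $C\|\zeta\|_w$.

Suppose that this is impossible. Then there are $\eps_n\to0$ and $\zeta_n$ with $\|\zeta_n\|_w\to0$, such that $\gamma_n=\Pi\zeta_n$ satisfies $\|\gamma_n\|_{\widetilde w}=1$. By the Schauder estimates, there are points $x_n$ with $|\gamma_n(x_n)|\ge c\,\widetilde w(x_n)$. Put $\rho_n=\rho(x_n)$.

If $\rho_n$ is bounded below along a subsequence, then $|\gamma_n|\ge c'\eps_n^\mu$ on a set of volume at least $c'\eps_n$. This contradicts the inequality
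\[
\|\gamma_n\|^2_{L^2}\le\|\zeta_n\|^2_{L^2}=o(\eps_n^{1+2\mu}),
\]
which follows from \eqref{eq:weight}. So $\rho_n\to0$, and we may assume that the points $x_n$ lie near one node $p$.

We rescale distances by $\rho_n^{-1}$, and rescale $\gamma_n$ so that its pointwise norm is divided by $\widetilde w(x_n)$. A subsequence converges locally in $C^1$ to a non-zero closed and co-closed form $\gamma_\infty$ on a limit space, which we lift to a finite cover when convenient. If $\rho_n/\eps_n\to\infty$, the circle collapses and the curvature of the circle bundle tends to zero. On local covers the limit is then the product of a Calabi--Yau threefold with $\R$, and $\gamma_\infty$ is invariant along $\R$. In that case it is equivalent to a pair $(\gamma_2,\gamma_3)$ of closed and co-closed forms on the threefold. Up to a further subsequence, one of the following occurs.
\begin{enumerate}
\item $p\notin\mO$ and $\rho_n\ll\eps_n$. The limit is $C$ and $\gamma_\infty=O(r^{-1})$. This contradicts Lemma \ref{lem:cone}.
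\item $p\notin\mO$ and $\rho_n\sim\eps_n$. The limit is $Z$ and $\gamma_\infty$ has zero periods. This contradicts Lemma \ref{lem:Z}.
\item $p\notin\mO$ and $\rho_n\gg\eps_n$, or $p\in\mO$ and $\rho_n\gg\eps_n^{1/3}$. The threefold is $N$, and $\gamma_2,\gamma_3$ are homogeneous of rate $-\mu$ or $-3\mu$. They vanish by our choice of $\mu$.
\item $p\in\mO$ and $\rho_n\sim\eps_n^{1/3}$. The threefold is the complement of the zero section in $T^*S^3$. The forms are $O(t^{-\eta})$ near this submanifold of codimension $3$, so they extend as closed and co-closed forms. The periods of $\gamma_n$ over $\{t\}\times SU(2)\times\{1\}$ vanish, and in the limit this gives $\int_{S^3}\gamma_3=0$. The form $\gamma_3$ is invariant under $\qi_1$, which reverses the orientation and fixes the zero section. Hence $\int_{S^3}*\gamma_3=0$ too. This contradicts Lemma \ref{lem:stenzel}.
\item $p\in\mO$ and $\eps_n\ll\rho_n\ll\eps_n^{1/3}$. The threefold is the flat space $\R^3\times(\R^3\setminus\{0\})$. The coefficients of $\gamma_\infty$ are harmonic functions which are $O(t^{-\eta})$. They extend to $\R^6$ and vanish by the mean value property on large balls.
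\item $p\in\mO$ and $\rho_n\sim\eps_n$. The limit is $\R^3\times\AH$. This contradicts Lemma \ref{lem:AH}.\qedhere
\end{enumerate}
\end{proof}

\section{Deformation to a torsion-free structure}\label{s:nonlinear}

\subsection{The fixed-point problem}

For a small $3$-form $\gamma$, write $\Theta(\varphi+\gamma)=*\varphi+D\Theta(\gamma)+Q(\gamma)$. The map $Q$ is smooth, equivariant, and vanishes to second order. By \cite[\S10.3]{Joyce},
\begin{equation}\label{eq:DTheta}
D\Theta(\gamma)=*\big(\tfrac43\pi_1+\pi_7-\pi_{27}\big)\gamma=-*\gamma+f(\gamma)*\varphi+\alpha(\gamma)\wedge\varphi ,
\end{equation}
where the function $f(\gamma)$ and the $1$-form $\alpha(\gamma)$ are defined by $f(\gamma)\varphi=\frac73\pi_1\gamma$ and $\alpha(\gamma)\wedge\varphi=2*\pi_7\gamma$.

Fix $\eta<\kappa$, where $\kappa$ is given by Proposition \ref{prop:error}. We look for $\gamma$ with $\|\gamma\|_w<\infty$ and $\xi\in\mV_\eps$ such that
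\begin{equation}\label{eq:fixed}
\gamma+\Lie_\xi\varphi=\Pi\big(\psi+f(\gamma)\psi+*Q(\gamma)\big).
\end{equation}
By \eqref{eq:weight}, as long as $\eps^{-\eta}\|\gamma\|_w$ and $\eps^{-\eta}\|\gamma'\|_w$ are small we have
\[
\|f(\gamma)\psi\|_w\le C\eps^{\kappa-\eta}\|\gamma\|_w,\qquad
\|Q(\gamma)-Q(\gamma')\|_w\le C\eps^{-\eta}\big(\|\gamma\|_w+\|\gamma'\|_w\big)\|\gamma-\gamma'\|_w .
\]
Consider the map sending $\gamma$ to the first component of the right-hand side of \eqref{eq:fixed}, in the decomposition of Proposition \ref{prop:Pi}. For small $\eps$, it is a contraction of a ball of radius $C'\eps^\kappa$. We obtain a solution with
\begin{equation}\label{eq:size}
\|\gamma\|_w\le C'\eps^\kappa,\qquad\sup|\gamma|=O(\eps^{\kappa-\eta}).
\end{equation}

The solution satisfies
\[
d\gamma=0,\qquad d^*\big(\gamma-f(\gamma)\psi-*Q(\gamma)\big)=d^*\psi-d^*\Lie_\xi\varphi .
\]
This system has injective symbol, as $\gamma$ and $\psi$ are small. Its right-hand side is smooth. Near the singular points it is $O(r^{\nu-1})$ with all derivatives, by the proof of Lemma \ref{lem:tip}. By elliptic regularity, $\gamma$ is smooth and $|\nabla^l\gamma|=O(r^{\nu-l})$ for every $l$.

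\subsection{Proof of Theorem \ref{thm:main}}

\paragraph{} We show that the closed $G_2$-structure $\widetilde\varphi=\varphi+\gamma$ is torsion-free, by adapting the argument of \cite[\S10.3]{Joyce}. Put $\hat\gamma=\gamma+\Lie_\xi\varphi$, $f=f(\hat\gamma)$ and $\alpha=\alpha(\hat\gamma)$. On the support of $\xi$ the structure $\varphi$ is torsion-free and $\psi=0$. Therefore $D\Theta(\Lie_\xi\varphi)=d\iota_\xi{*\varphi}$ and $f\psi=f(\gamma)\psi$. Using \eqref{eq:DTheta} and $*\varphi=\Psi+*\psi$, we obtain
\[
\Theta(\widetilde\varphi)=(1+f)\Psi+\alpha\wedge\varphi-d\iota_\xi{*\varphi}+*\big(\psi+f(\gamma)\psi+*Q(\gamma)-\hat\gamma\big).
\]
The last term is closed by \eqref{eq:fixed}. Hence
\begin{equation}\label{eq:torsion}
d\Theta(\widetilde\varphi)=df\wedge\Psi+d\alpha\wedge\varphi .
\end{equation}

Near the singular points $f$ and $\alpha$ are $O(r^{-1})$. So $df$ and $d\alpha$ are square-integrable, and Stokes' theorem applies without boundary terms:
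\[
\int d\alpha\wedge d\alpha\wedge\varphi=0,\qquad\int d\alpha\wedge df\wedge\Psi=0 .
\]
Let $E=\sup|\gamma|+\sup|\psi|$ and $I=\|df\|^2_{L^2}+\|d\alpha\|^2_{L^2}$. Recall that $*(\,\cdot\wedge\varphi)$ acts by $2$ on $\Lambda^2_7$ and by $-1$ on $\Lambda^2_{14}$. The two identities give
\[
\|d\alpha\|^2_{L^2}=3\|\pi_7d\alpha\|^2_{L^2},\qquad
\big|\langle df\wedge*\varphi,\ \pi_7d\alpha\wedge\varphi\rangle_{L^2}\big|\le CEI .
\]
Since $\widetilde\varphi$ is closed, $d\Theta(\widetilde\varphi)$ has no component of type $7$ with respect to $\widetilde\varphi$ \cite{Bryant}. By \eqref{eq:torsion},
\[
\|df\wedge*\varphi+\pi_7d\alpha\wedge\varphi\|^2_{L^2}\le CE^2I .
\]
Together these imply $I\le CEI$. For small $\eps$ we conclude that $I=0$, and $\widetilde\varphi$ is torsion-free.

\paragraph{} By Theorem \ref{thm:FHN} and the decay of $\gamma$, each singular point of $M_\eps$ is a conical singularity of $\widetilde\varphi$, modelled on $C/\Gamma_p$.

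If the restricted holonomy group were smaller than $G_2$, it would be trivial, $SU(2)$ or $SU(3)$. There would then be a parallel unit vector field on the universal cover of a punctured neighbourhood of a singular point. Rescaling would produce one on $C$, which is impossible. Thus the holonomy group is $G_2$.

Finally, by \eqref{eq:size} the metrics of $\widetilde\varphi$ and $\varphi$ agree up to a factor $1+o(1)$. The circle fibres and the modified regions have diameters tending to zero, so $M_\eps$ converges to $X/\sigma$. This completes the proof of Theorem \ref{thm:main}.\qed

\section{An example}\label{s:example}

\subsection{A double octic with isolated real points}

\paragraph{} Let $q(z)$ be a symmetric $3\times3$ matrix and $a(z)$ a column vector of length $3$, whose entries are real quadratic forms in $z=(z_0,\dots,z_3)$. We require that $q$ be positive definite on $\R\PP^3$, and that $a=0$ have eight distinct real solutions, all transverse. These conditions are open. They hold for $q=(\sum z_i^2)\mathrm{Id}$ and $a_i=z_i^2-z_0^2$. We may therefore also assume that $(q,a)$ is general in the Zariski sense. Set
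\[
\hat X=\{(x,z)\in\PP^2\times\PP^3:\ x^Tq(z)x=0,\ a(z)^Tx=0\}.
\]
This is a smooth complete intersection of ample divisors of bidegrees $(2,2)$ and $(1,2)$, so its canonical bundle is trivial. Complex conjugation $\sigma$ acts freely on it, because $q$ is positive definite on $\R\PP^3$. By the Lefschetz theorem, $H^2(\hat X;\R)$ is spanned by the hyperplane classes $H_1$ of $\PP^2$ and $H_2$ of $\PP^3$. From $[\hat X]=2H_1^2+6H_1H_2+4H_2^2$ we read off
\begin{equation}\label{eq:numbers}
H_2^3=2,\qquad H_1H_2^2=6,\qquad H_1^2H_2=4 .
\end{equation}

\paragraph{} The projection $\hat X\to\PP^3$ has degree $2$, and its discriminant is the determinant of
\[
S=\begin{pmatrix}q&a\\a^T&0\end{pmatrix},\qquad\det S=-a^T\mathrm{adj}(q)\,a .
\]
Its Stein factorisation is the double octic $X=\{y^2=\det S(z)\}$. The map $\hat X\to X$ is an isomorphism away from the fibres of positive dimension, which are of two kinds.

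Over each of the eight zeros of $a$, the fibre is a smooth conic. The $a_i$ are local coordinates there and $\mathrm{adj}(q)$ is positive definite. So $X$ has a real node at each of these points.

Over a point where $a\ne0$ and $q$ vanishes on $a^\perp$, the fibre is a line. For general $q$, the three coefficients $q_{11},q_{12},q_{22}$ of $q|_{a^\perp}$ vanish transversely. Locally $X$ is given by $y^2=q_{12}^2-q_{11}q_{22}$, which is again a node. These are exactly the points where $S$ has rank at most $2$. The variety of symmetric $4\times4$ matrices of rank at most $2$ has codimension $3$ and degree $10$ \cite{HT}. The entries of $S$ are quadrics, so there are $80$ such nodes. None of them is real, since $q$ is definite on $\R\PP^3$. They form $40$ conjugate pairs.

The threefold $X$ is polarised by $H_2$, and it is smoothed by deforming the octic. Thus (H1) holds.

\subsection{Proof of Theorem \ref{thm:example}}

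\paragraph{} We have $H^2(X^\circ;\R)=H^2(\hat X;\R)$. The charge $k_p(D)$ is the degree of $D$ on the exceptional curve over $p$, up to a sign depending only on $p$. Let $L_0$ be the restriction of $\mathcal O(1,-3)$, with its natural real structure. It has degree $1$ on the lines and degree $2$ on the conics. By \eqref{eq:numbers},
\[
c_1(L_0)\cdot H_2^2=0,\qquad c_1(L_0)^2\cdot H_2=-14 .
\]
Choose one real node $p_0$. After replacing $L_0$ by its dual if necessary, its charge at $p_0$ is $-2$. Put $L=L_0^{\otimes2}$ and $\mO=\{p_0\}$. Then (H2) holds and $k_{p_0}=-4$.

It suffices to check the balancing condition on the basis $H_2,c_1(L)$, with $[\omega]=H_2$. For $D=H_2$ both sides vanish. For $D=c_1(L)$ it reads $-56=-4\tau_{p_0}$. So (H3) holds with $\tau_{p_0}=14$.

\paragraph{} Theorem \ref{thm:main} now gives a space $M_\eps$ with $40$ singular points of link $G/\Z_2$ and $7$ of link $G/Q_8$. Let $Y_0$ be the unit circle bundle of $L_0$. Squaring defines a double cover $Y_0/\sigma\to Y/\sigma$. We may choose the local identifications of Section \ref{s:approx} for $Y_0$, and use the induced ones for $Y$.

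Near $p_0$ the cover is then $G/\langle\qi_1\rangle\to G/Q_8$. It extends to the unbranched cover $G\times_{SU(2)}\widetilde\AH\to B$. We obtain a connected double cover of $M^\circ_\eps$, to which we pull back $\widetilde\varphi$. Over the $40$ ends corresponding to the pairs of lines, its cross-section is $G=S^3\times S^3$. Over the $7$ ends corresponding to the remaining conics, it is $G/\langle\qi_1\rangle$, and $\langle\qi_1\rangle\simeq\Z_4$. Adding one point to each end gives the space of Theorem \ref{thm:example}.\qed

\end{document}
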